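\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sol}{sol}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\re}{Re}

\title{The Gritzmann--Wills Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gritzmann and Wills conjectured that the number of balls in a finite packing is at most a linear combination of the intrinsic volumes of the convex hull of the centers, with Rogers's simplex bounds as coefficients. We prove this in every dimension and find all cases of equality. As an application, a sausage has the smallest convex hull among packings of $n$ unit balls when $n\le12$ in dimension three, and when $n\le 9100$ in dimension four.
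\end{abstract}

\section{Introduction}

In this article a \emph{packing} is a nonempty finite set $\Lambda\subset\R^d$ whose points have mutual distances at least $2$. Its points are the centers of non-overlapping unit balls. It is a \emph{sausage} if the points lie on a line at consecutive distances $2$.

Let $B$ be the unit ball of $\R^d$, and let $\kappa_k$ be the volume of the unit ball of $\R^k$. The intrinsic volumes $V_k(P)$ of a compact convex set $P$ are defined by Steiner's formula
\[
\vol(P+\rho B)=\sum_{k=0}^d\kappa_{d-k}\,\rho^{d-k}\,V_k(P).
\]
They do not depend on the dimension of the ambient space.

Let $\sigma_k$ be the fraction of a regular $k$-simplex of edge $2$ that is covered by the unit balls at its vertices. Put $\alpha_k=\sigma_k/\kappa_k$ and $\alpha_0=1$. Then
\[
\alpha_1=\tfrac12,\quad \alpha_2=\tfrac1{2\sqrt3},\quad \alpha_3=0.18612\ldots,\quad \alpha_4=0.13127\ldots.
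\]
The Gritzmann--Wills conjecture is the inequality in the following theorem.

\begin{theorem}\label{thm:gw}
Every packing $\Lambda\subset\R^d$ satisfies
\begin{equation}\label{eq:gw}
\#\Lambda\le\sum_{k=0}^d\frac{\sigma_k}{\kappa_k}\,V_k(\conv\Lambda).
\end{equation}
Equality holds if and only if $\conv\Lambda$ has a triangulation with vertex set $\Lambda$ into regular simplices of edge $2$.
\end{theorem}

The extremal packings are sausages, convex patches of the planar triangular tiling, regular simplices, and pairs of regular simplices with a common facet.

Intrinsic volumes are monotone, so $\conv\Lambda$ may be replaced by any convex body that contains $\Lambda$. In particular, a convex body $K$ contains at most $\sum\alpha_k(2/\lambda)^kV_k(K)$ points of any lattice with minimum distance $\lambda$.

\subsection{History}

In the plane, (\ref{eq:gw}) reads
\[
\#\Lambda\le \frac{\text{area}}{2\sqrt3}+\frac{\text{perimeter}}4+1 .
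\]
This is Groemer's inequality of 1960 \cite{Gro}. Oler proved a version for normed planes \cite{Oler}. In higher dimensions, the leading term of (\ref{eq:gw}) is Rogers's theorem of 1958 that an infinite packing has density at most $\sigma_d$ \cite{Rog58}.

The conjecture comes from the work of Gritzmann and Wills on bounds for the number of lattice points in terms of intrinsic volumes \cite{GW86}; see also their survey \cite{GW93}. It asks for a common extension of the theorems of Groemer and Rogers. Regular simplices of every dimension give equality, so no coefficient can be lowered while the others are kept. We know of no earlier proof in any dimension $d\ge3$.

\subsection{The sausage problem}

L. Fejes T\'oth conjectured in 1975 that for $d\ge5$ a sausage minimizes $\vol(\conv\Lambda+B)$ among packings of given cardinality. Betke, Henk, and Wills proved this in high dimensions by estimating the volume inside each Voronoi cell \cite{BHW}. Betke and Henk reached $d\ge42$ \cite{BH}. The conjecture was settled for all $d\ge5$ in 2026; see \cite{Sau} and the account of Stolzenberg's proof in \cite{MW}, which also works cell by cell. Inequality (\ref{eq:gw}) is a stronger statement, and Section~\ref{sec:sausage} recovers the sausage theorem from it by a comparison of coefficients.

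In dimensions three and four, sausages are eventually beaten. This is known to happen with $56$ balls in dimension three \cite{HW}, and with at most $338{,}196$ balls in dimension four \cite{Chun}. The proofs of optimality known to us reach only four balls in either dimension \cite{BG,Bor}. Theorem~\ref{thm:gw} extends the range considerably.

\begin{corollary}\label{cor:low}
Suppose that $d=3$ and $n\le12$, or that $d=4$ and $n\le9100$. Then sausages are the only packings of $n$ points in $\R^d$ that minimize $\vol(\conv\Lambda+B)$.
\end{corollary}

\subsection{The Dodecahedral conjecture}

The plan of the proof is taken from the work of Hales and McLaughlin on the Dodecahedral conjecture \cite{HM}. They bound one truncated Voronoi cell at a time. They cut it into pieces by cones at its center and score each piece by its volume minus a multiple of its solid angle. Simplices whose faces have circumradius at most $\sqrt2$ receive special treatment.

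The main difference here is that the truncation is soft. A point of the cell is counted with a weight that decreases with its distance from $\conv\Lambda$. The weight leaves no room for approximation, because the estimate must be exact for regular simplices of all dimensions at once. Its construction, together with the tail inequality of Theorem~\ref{thm:weight}, is the principal new step. No computer is needed.

Several other tools are borrowed. The dissection into orthoschemes and their comparison with the regular case are due to Rogers \cite{Rog58}. Stopping that dissection at radius $\sqrt2$ is an idea of Marchal in dimension three \cite{Mar}. The Gaussian integral for intrinsic volumes is Hadwiger's \cite{Had}. The representation of $\sigma_k$ by a complex integral goes back to Daniels; see \cite[Ch.~7]{Rog64}.

\section{Outline}

This section states the local form of the theorem and deduces (\ref{eq:gw}) from it.

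\subsection{Formulation}

For $k\ge0$ and $\eta\ge0$, define
\[
Q_k(\eta)=\int_{y_1\ge\cdots\ge y_k\ge\eta}
\exp\Bigl(-\frac12\sum_{i=1}^k\frac{y_i^2}{i(i+1)}-\frac{\eta^2}{2(k+1)}\Bigr)\,dy .
\]
When $k=0$ there is no integration, and $Q_0(\eta)=e^{-\eta^2/2}$. Lemma~\ref{lem:Q} shows that
\begin{equation}\label{eq:Q0}
k!\,Q_k(0)=(4\pi)^{k/2}\alpha_k .
\end{equation}

\begin{theorem}\label{thm:weight}
There is a probability density $p$ on $(0,\infty)$ such that the functions
\[
U_k(\eta)=\int_\eta^\infty\frac{(t-\eta)^k}{k!}\,p(t)\,dt
\]
satisfy $U_k(0)=Q_k(0)$ and $U_k(\eta)>Q_k(\eta)$ for all $k\ge0$ and all $\eta>0$.
\end{theorem}

Fix this density. The \emph{weight} in dimension $d$ is the decreasing function
\[
w(r)=(4\pi)^{-d/2}\int_0^\infty t^d\,e^{-t^2r^2/4}\,p(t)\,dt,\qquad r\ge0 .
\]
The Voronoi cell of $v\in\Lambda$ is the polyhedron
\[
\Omega(\Lambda,v)=\{x\in\R^d: |x-v|\le|x-v'|\text{ for all }v'\in\Lambda\},
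\]
which may be unbounded. The conjecture is proved in the following local form.

\begin{theorem}\label{thm:local}
Let $\Lambda\subset\R^d$ be a packing and let $P=\conv\Lambda$. For every $v\in\Lambda$,
\[
\int_{\Omega(\Lambda,v)}w(\dist(x,P))\,dx\ge1 .
\]
\end{theorem}

\subsection{Proof outline}\label{sec:outline}

Up to null sets, space is partitioned into the orthogonal sums $F+N_F$, where $F$ is a face of $P$ and $N_F$ is its normal cone. Also, $V_k(P)=\sum\vol_k(F)\ext(F)$, where the sum runs over the $k$-faces and $\ext(F)$ is the fraction of its linear span that $N_F$ occupies. Integration over each $F+N_F$ gives Hadwiger's formula
\[
(4\pi)^{-d/2}t^d\int_{\R^d}e^{-t^2\dist(x,P)^2/4}\,dx=\sum_{k=0}^d(4\pi)^{-k/2}t^k\,V_k(P).
\]
By Theorem~\ref{thm:weight} and (\ref{eq:Q0}), the $k$th moment of $p$ is $(4\pi)^{k/2}\alpha_k$. Hence
\[
\int_{\R^d}w(\dist(x,P))\,dx=\sum_{k=0}^d\alpha_kV_k(P).
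\]
The Voronoi cells tile space, so Theorem~\ref{thm:local} implies (\ref{eq:gw}).

Section~\ref{sec:weight} constructs $p$ and does not involve packings. Section~\ref{sec:geom} cuts a Voronoi cell into pieces and bounds the distance to $P$ on each piece. Section~\ref{sec:main} shows that the weight of each piece is at least its share of the full solid angle, and then treats equality. Section~\ref{sec:sausage} gives the applications.

\section{Construction of the Weight}\label{sec:weight}

This section proves Theorem~\ref{thm:weight}.

\subsection{Simplex integrals}

\begin{lemma}\label{lem:Q}
For $k\ge0$ and $\eta\ge0$,
\begin{equation}\label{eq:Qsym}
Q_k(\eta)=(k+1)\int_{[0,\infty)^k}
\exp\Bigl(-\frac{|x|^2}2-\frac{(\eta+x_1+\cdots+x_k)^2}2\Bigr)\,dx .
\end{equation}
Moreover, (\ref{eq:Q0}) holds.
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. For $k\ge1$, symmetry shows that the right side is $(k+1)!$ times the integral over $x_1\ge\cdots\ge x_k\ge0$. Put $g_0=\eta+\sum x_i$, and for $1\le i\le k$ put $g_i=-x_i$ and
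\[
y_i=g_0+\cdots+g_{i-1}-ig_i=\eta+(i+1)x_i+x_{i+1}+\cdots+x_k .
\]
The map $x\mapsto y$ has determinant $(k+1)!$. With $x_{k+1}=0$ and $y_{k+1}=\eta$, we have $y_i-y_{i+1}=(i+1)(x_i-x_{i+1})$. So the domain becomes $y_1\ge\cdots\ge y_k\ge\eta$. The linear forms $y_1,\ldots,y_k$ and $\eta=\sum g_i$ in the variables $g_i$ are mutually orthogonal, whence
\[
\sum_{i=0}^kg_i^2=\sum_{i=1}^k\frac{y_i^2}{i(i+1)}+\frac{\eta^2}{k+1}.
\]
This proves (\ref{eq:Qsym}).

Let $\Delta=\conv\{0,v_1,\ldots,v_k\}\subset\R^k$ be regular of edge $2$. Let $\beta$ be the fraction of $\R^k$ occupied by its cone at $0$, so that $\alpha_k=(k+1)\beta/\vol(\Delta)$. Integration of a Gaussian over the cone gives
\[
\beta=(4\pi)^{-k/2}\,k!\,\vol(\Delta)\int_{[0,\infty)^k}e^{-|\sum x_iv_i|^2/4}\,dx .
\]
Since $|\sum x_iv_i|^2=2|x|^2+2(\sum x_i)^2$, identity (\ref{eq:Q0}) follows from (\ref{eq:Qsym}).
\end{proof}

\subsection{Contour integrals}

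Let $\xi$ be a standard normal random variable. For $\re z>0$, define
\[
m(z)=\int_0^\infty e^{-t^2/2-zt}\,dt=\E\,\frac1{z+i\xi}.
\]
Integration by parts gives $m'=zm-1$. Write $x=\re z$. Then $|m|\le1/x$ and $\re m=x\,\E|z+i\xi|^{-2}$. Jensen's inequality gives both $\re m\ge x|m|^2$ and $\re m\ge x/(|z|^2+1)$. In particular, $m$ has no zeros in the half-plane. Put
\[
H=1/m,\qquad G=H-z .
\]
The preceding remarks show that
\begin{equation}\label{eq:HG}
m'=-Gm,\qquad H'=GH,\qquad \re G\ge0,\qquad |H|\le\frac{|z|^2+1}{x}.
\end{equation}

Let $f$ be holomorphic for $\re z>0$, with polynomial growth on each half-plane $\re z\ge x_0>0$. Define
\[
\langle f\rangle=\frac1{\sqrt{2\pi}}\int_{-\infty}^\infty e^{(x+i\tau)^2/2}f(x+i\tau)\,d\tau .
\]
By Cauchy's theorem this does not depend on $x>0$. Integration by parts and the Gaussian integral give
\begin{equation}\label{eq:bracket}
\langle zf+f'\rangle=0,\qquad \langle e^{-\eta z}\rangle=e^{-\eta^2/2}\quad(\eta\ge0).
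\end{equation}

For every integer $k$, possibly negative, and for $a,b\ge0$, set
\[
J_k(a,b)=\langle m^ke^{-aH-bz}\rangle,\qquad \Psi_k=(k+1)J_k+aJ_{k-1}.
\]
These functions are real, by symmetry under complex conjugation. By (\ref{eq:HG}), they are smooth on the closed quadrant and may be differentiated under the integral. Thus
\begin{equation}\label{eq:da}
\partial_aJ_k=-J_{k-1},\qquad \partial_a\Psi_k=-\Psi_{k-1}.
\end{equation}
For $k\ge0$, write $m^k$ as a $k$-fold integral and use (\ref{eq:bracket}) and (\ref{eq:Qsym}). The result is
\begin{equation}\label{eq:JQ}
(k+1)J_k(0,\eta)=Q_k(\eta).
\end{equation}
In the rest of this section, $\ell=a+b$.

\begin{lemma}\label{lem:transport}
For every integer $k$,
\[
\Psi_k(a,b)=(k+1)J_k(0,\ell)+\int_0^a(\ell-\tau)\,J_k(\tau,\ell-\tau)\,d\tau .
\]
\end{lemma}

\begin{proof}
Let $f=m^ke^{-aH-bz}$. Then $\Psi_k=\langle(k+1+aH)f\rangle$ and $(\partial_a-\partial_b)f=-Gf$, so
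\[
(\partial_a-\partial_b)\Psi_k=\bigl\langle\bigl(H-(k+1)G-aGH\bigr)f\bigr\rangle .
\]
On the other hand, (\ref{eq:HG}) and $z=H-G$ give
\[
zf+f'=\bigl(H-(k+1)G-aGH-b\bigr)f .
\]
By (\ref{eq:bracket}), it follows that $(\partial_a-\partial_b)\Psi_k=bJ_k$. Integrate this along the segment from $(0,\ell)$ to $(a,b)$.
\end{proof}

\begin{lemma}\label{lem:far}
For each integer $k$, we have $J_k(a,b)=O(\ell^{-k}e^{-\ell^2/2})$ uniformly for $\ell\ge1$. Also, $J_{-1}(a,b)>0$ whenever $\ell$ is sufficiently large.
\end{lemma}

\begin{proof}
Integration along the line $\re z=\ell$ gives
\[
J_k(a,b)=e^{-\ell^2/2}\,\E\bigl[m^ke^{-aG}\bigr],
\]
where the functions are evaluated at $\ell+i\xi$. For $\ell\ge1$, we have $|e^{-aG}|\le1$, $|m|\le1/\ell$, and $|H|\le\ell(2+\xi^2)$. The first claim follows.

Fix $\xi$ and let $\ell\to\infty$. Rescaling the variable $t$ in the definition of $m$ shows that $\ell m\to1$ and $-\ell^2m'\to1$. Thus $H/\ell\to1$ and $\ell G\to1$. For $0\le a\le\ell$,
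\[
|e^{-aG}-e^{-a/\ell}|\le\min(2,|\ell G-1|).
\]
By dominated convergence, $\E[He^{-aG}]/\ell-e^{-a/\ell}$ tends to $0$ uniformly in $a\in[0,\ell]$. Since $e^{-a/\ell}\ge1/e$, the second claim follows.
\end{proof}

\subsection{Positivity}

The next lemma propagates positivity inward from infinity.

\begin{lemma}\label{lem:pos}
$J_k(a,b)>0$ for all $k\ge-1$ and all $a,b\ge0$.
\end{lemma}

\begin{proof}
By (\ref{eq:da}) and Lemma~\ref{lem:far},
\begin{equation}\label{eq:tail}
J_k(a,b)=\int_a^\infty J_{k-1}(\tau,b)\,d\tau .
\end{equation}
So it is enough to treat $k=-1$. In that case Lemma~\ref{lem:transport} reads
\begin{equation}\label{eq:minus}
\Psi_{-1}(a,b)=aJ_{-2}(a,b)=\int_0^a(\ell-\tau)\,J_{-1}(\tau,\ell-\tau)\,d\tau .
\end{equation}
The subset of the quadrant where $J_{-1}\le0$ is compact by Lemma~\ref{lem:far}. Suppose that it is nonempty, and choose a point $(a_0,b_0)$ in it with $a_0+b_0$ maximal. If $a>a_0$, then $J_{-1}$ is positive at all points with coordinate sum $a+b_0$. Hence $J_{-2}(a,b_0)>0$ by (\ref{eq:minus}). Now (\ref{eq:tail}) gives $J_{-1}(a_0,b_0)>0$, a contradiction.
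\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Define $p(t)=\Psi_{-1}(t,0)$. It is positive for $t>0$ by (\ref{eq:minus}) and Lemma~\ref{lem:pos}. By (\ref{eq:da}) and the decay in Lemma~\ref{lem:far}, the function $\Psi_k(\cdot,0)$ is obtained from $p$ by integrating $k+1$ times up to infinity. That is, $U_k(\eta)=\Psi_k(\eta,0)$. Lemma~\ref{lem:transport} and (\ref{eq:JQ}) now give
\[
U_k(\eta)=Q_k(\eta)+\int_0^\eta(\eta-\tau)\,J_k(\tau,\eta-\tau)\,d\tau .
\]
The integral vanishes for $\eta=0$ and is positive for $\eta>0$. In particular, $\int p=U_0(0)=Q_0(0)=1$.
\end{proof}

\section{Geometry of Voronoi Cells}\label{sec:geom}

Fix a packing $\Lambda$ with convex hull $P$. After a translation, the cell under consideration is $\Omega=\Omega(\Lambda,0)$.

\subsection{Small sets}

For a nonempty subset $S\subset\Lambda$, let $c(S)$ and $R(S)$ be the center and radius of the smallest closed ball containing $S$. We use the standard fact that $c(S)$ is a convex combination of points of $S$ on the boundary of this ball. Call $S$ \emph{small} if $R(S)<\sqrt2$. The next proof is the familiar argument with obtuse angles, as in Rankin \cite{Ran}.

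\begin{lemma}\label{lem:small}
Let $S$ be a small set of $k+1$ points, with $c=c(S)$ and $R=R(S)$.
\begin{enumerate}
\item The set $S$ is affinely independent. Its points have distance $R$ from $c$, and all other points of $\Lambda$ have greater distance.
\item $R^2\ge2k/(k+1)$, with equality only if all distances in $S$ are $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Carath\'eodory's theorem, $c=\sum\lambda_iv_i$ is a convex combination of affinely independent points $v_i\in S$ at distance $R$ from $c$. Suppose that a further point $v\in\Lambda$ satisfies $|v-c|\le R$. Then
\[
2(v-c)\cdot(v_i-c)\le2R^2-4<0
\]
for every $i$. This contradicts $\sum\lambda_i(v_i-c)=0$, and the first part follows. For the second, note that
\[
0\le\Bigl|\sum_i(v_i-c)\Bigr|^2=(k+1)^2R^2-\sum_{i<j}|v_i-v_j|^2\le(k+1)^2R^2-2k(k+1).\qedhere
\]
\end{proof}

For $0\in S\subset\Lambda$, define the face
\[
F(S)=\{x\in\Omega:|x-v|=|x|\text{ for all }v\in S\}.
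\]
If $S$ is small with $k+1$ points, then $F(S)$ lies in the $(d-k)$-plane $c(S)+(\lin S)^\perp$. By Lemma~\ref{lem:small}, it contains a neighborhood of $c(S)$ in that plane. Faces of the other kind obey a distance bound.

\begin{lemma}\label{lem:large}
If $0\in S$, the set $S$ is not small, and $y\in F(S)$, then
\[
\dist(y,P)^2\le|y|^2-2 .
\]
\end{lemma}

\begin{proof}
Write $c(S)=\sum\lambda_iv_i\in P$ as a convex combination of points of $S$ at distance $R(S)$ from $c(S)$. Then
\[
|y|^2=\sum\lambda_i|y-v_i|^2=|y-c(S)|^2+R(S)^2\ge\dist(y,P)^2+2.\qedhere
\]
\end{proof}

\subsection{Chains}

A \emph{chain} $C$ of length $k$ is a sequence of small sets
\[
\{0\}=S_0\subset S_1\subset\cdots\subset S_k,\qquad \#S_i=i+1 .
\]
Affine independence forces $k\le d$. Write $c_i=c(S_i)$, $R_i=R(S_i)=|c_i|$, and $e_i=c_i-c_{i-1}$. All the points $c_i$ belong to $P$.

The vector $e_i$ lies in $\lin S_i$. It is orthogonal to $\lin S_{i-1}$, because each of $c_i$ and $c_{i-1}$ is equidistant from the points of $S_{i-1}$. It is nonzero by Lemma~\ref{lem:small}. Thus $e_1,\ldots,e_k$ is an orthogonal basis of $\lin S_k$, and $|e_i|^2=R_i^2-R_{i-1}^2$.

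If $k=d$, attach to $C$ the orthoscheme
\[
X(C)=\Bigl\{\sum T_ie_i:1\ge T_1\ge\cdots\ge T_d\ge0\Bigr\}=\conv\{c_0,\ldots,c_d\}\subset P .
\]

Suppose that $k<d$. A \emph{direction} of $C$ is a unit vector $u$ orthogonal to $\lin S_k$. Directions are measured by surface measure $du$, which is counting measure if $k=d-1$. Let $\theta(u)$ be the reciprocal of the length of the part of the ray $c_k+[0,\infty)u$ that lies in $F(S_k)$. In particular, $\theta(u)=0$ if the ray never leaves the face. For a Borel set $A$ of directions, put
\begin{equation}\label{eq:X}
X(C,A)=\Bigl\{\sum_{i=1}^kT_ie_i+su: u\in A,\ s>0,\ 1\ge T_1\ge\cdots\ge T_k\ge\theta(u)s\Bigr\}.
\end{equation}
For $k=0$, the last condition means $1\ge\theta(u)s$. Write $X(C)$ when $A$ is the set of all directions. The chain of length $0$ has $X(C)=\Omega\setminus\{0\}$.

The cone of positive multiples of $X(C,A)$ is obtained by deleting the upper bound $1$ in (\ref{eq:X}). A point of this cone determines $u$. Hence disjoint sets of directions give disjoint cones, and null sets of directions give null cones.

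\subsection{Pieces}

Let $C$ have length $k<d$. Say that $v\in\Lambda\setminus S_k$ \emph{extends} $C$ if $S_k\cup\{v\}$ is small, and write $C_v$ for the longer chain. The function $|x-v|^2-|x|^2$ is affine, is nonnegative on $\Omega$, and is positive at $c_k$. It vanishes on $F(S_k\cup\{v\})$, which is a facet of $F(S_k)$. Let $A_v$ be the set of directions whose rays leave $F(S_k)$ through this facet. A direction is \emph{free} if it belongs to none of the sets $A_v$. Let $A_{\rm free}$ be the set of free directions.

\begin{lemma}\label{lem:split}
The sets $A_v$ overlap only in null sets. The sets $X(C,A_v)$ and $X(C_v)$ agree outside a finite union of proper linear subspaces.
\end{lemma}

\begin{proof}
If $v\ne v'$ both extend $C$, then $c(S_k\cup\{v\})$ does not belong to $F(S_k\cup\{v'\})$, by Lemma~\ref{lem:small}. The two facets are therefore distinct. This proves the first claim.

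With $T=\theta(u)s$, the set $X(C,A_v)$ consists of the points
\[
\sum_{i=1}^kT_ie_i+T(y-c_k)=\sum_{i=1}^kT_ie_i+Te_{k+1}+T(y-c_{k+1}),
\]
where $y\in F(S_k\cup\{v\})$ and $1\ge T_1\ge\cdots\ge T_k\ge T>0$. Put $T_{k+1}=T$. This is the description of $X(C_v)$, apart from points with $T_{k+1}=0$ and, when $k+1<d$, points of $\lin S_{k+1}$.
\end{proof}

A \emph{piece} of $\Omega$ is either a set $X(C)$ with $C$ of length $d$, or a set $X(C,A_{\rm free})$ with $C$ of smaller length. Apply Lemma~\ref{lem:split} repeatedly, starting from the chain of length $0$. It shows that, up to null sets, the finitely many pieces partition $\Omega$ and their cones partition $\R^d$.

\begin{lemma}\label{lem:dist}
Let $u$ be a free direction of a chain of length $k<d$, and put
\[
q(u)=1-(2-R_k^2)\,\theta(u)^2 .
\]
Every point $x=\sum T_ie_i+su$ as in (\ref{eq:X}) satisfies $\dist(x,P)^2\le q(u)s^2$.
\end{lemma}

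\begin{proof}
The point $\sum T_ie_i$ is a convex combination of $c_0,\ldots,c_k$, so it lies in $P$. This settles the case $\theta(u)=0$.

Otherwise, let $y=c_k+u/\theta(u)$ be the point where the ray leaves $F(S_k)$. It lies in $F(S_k\cup\{v\})$ for some $v\in\Lambda\setminus S_k$. Since $u$ is free, $S_k\cup\{v\}$ is not small. Lemma~\ref{lem:large} gives
\[
\dist(y,P)^2\le R_k^2+\theta(u)^{-2}-2=q(u)/\theta(u)^2 .
\]
Set $T_0=1$ and $T_{k+1}=\theta(u)s$. Then $x$ is the convex combination
\[
x=\sum_{i=0}^k(T_i-T_{i+1})c_i+T_{k+1}y .
\]
Since each $c_i$ lies in $P$, it follows that $\dist(x,P)\le\theta(u)s\,\dist(y,P)$.
\end{proof}

\section{The Main Estimate}\label{sec:main}

Let $X$ be either $\Omega$ or one of its pieces, and let $\widehat X$ be the cone of positive multiples of $X$. Define
\[
\sol(X)=(4\pi)^{-d/2}\int_{\widehat X}e^{-|x|^2/4}\,dx,\qquad
\mu(X)=\int_Xw(\dist(x,P))\,dx-\sol(X).
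\]
The solid angle is normalized so that $\sol(\Omega)=1$. Thus Theorem~\ref{thm:local} asserts that $\mu(\Omega)\ge0$. Since $\mu(\Omega)$ is the sum of $\mu$ over the pieces, it is a consequence of the following estimate.

\begin{theorem}\label{thm:piece}
Every piece $X$ satisfies $\mu(X)\ge0$. The inequality is strict in each of the following cases.
\begin{enumerate}
\item The chain has length $d$, and $R_d^2>2d/(d+1)$.
\item The chain has length less than $d$, and its free directions with $\theta(u)>0$ have positive measure.
\end{enumerate}
\end{theorem}

\subsection{Proof of the estimate}

\begin{proof}
Let $C$ be the chain of $X$, and let $k$ be its length. Put $D=(4\pi)^{-d/2}\prod_{i=1}^k|e_i|$ and
\[
Q_C(\eta)=\int_{y_1\ge\cdots\ge y_k\ge\eta}
\exp\Bigl(-\frac14\sum_{i=1}^k|e_i|^2y_i^2-\frac14(2-R_k^2)\eta^2\Bigr)\,dy .
\]
With $y_{k+1}=\eta\ge0$, summation by parts and Lemma~\ref{lem:small} give
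\begin{align*}
\sum_{i=1}^k|e_i|^2y_i^2+(2-R_k^2)\eta^2
&=\sum_{i=1}^kR_i^2(y_i^2-y_{i+1}^2)+2\eta^2\\
&\ge\sum_{i=1}^k\frac{2i}{i+1}(y_i^2-y_{i+1}^2)+2\eta^2\\
&=\sum_{i=1}^k\frac{2y_i^2}{i(i+1)}+\frac{2\eta^2}{k+1}.
\end{align*}
Together with Theorem~\ref{thm:weight}, this yields
\begin{equation}\label{eq:compare}
Q_C(\eta)\le Q_k(\eta)\le U_k(\eta).
\end{equation}
The first inequality is strict if $R_k^2>2k/(k+1)$. The second is strict if $\eta>0$.

Suppose that $k=d$. Then $X\subset P$ and $\vol(X)=\prod|e_i|/d!$. So the integral of the weight over $X$ is $w(0)\vol(X)=D\,U_d(0)$. The solid angle is $D\,Q_C(0)$, and (\ref{eq:compare}) gives the result.

Suppose that $k<d$. In the coordinates (\ref{eq:X}), the volume element is
\[
\Bigl(\prod|e_i|\Bigr)\,s^{d-k-1}\,dT\,ds\,du .
\]
Insert the definition of $w$ and apply Lemma~\ref{lem:dist}, using that $p$ is positive. For fixed $t$, substitute $y_i=tT_i$ and $r=ts$. This absorbs the factor $t^d$. The region $t\ge y_1\ge\cdots\ge y_k\ge\theta(u)r$ has volume $(t-\theta(u)r)^k/k!$ when $t\ge\theta(u)r$, and is empty otherwise. Integration against $p(t)$ therefore gives
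\[
\int_Xw(\dist(x,P))\,dx\ge D\int_{A_{\rm free}}\int_0^\infty r^{d-k-1}e^{-q(u)r^2/4}\,U_k(\theta(u)r)\,dr\,du .
\]
The cone $\widehat X$ consists of the points $\sum y_ie_i+ru$ with $u$ free, $r>0$, and $y_1\ge\cdots\ge y_k\ge\theta(u)r$. The squared norm of such a point is
\[
\sum_{i=1}^k|e_i|^2y_i^2+(2-R_k^2)(\theta(u)r)^2+q(u)r^2 .
\]
Hence
\[
\sol(X)=D\int_{A_{\rm free}}\int_0^\infty r^{d-k-1}e^{-q(u)r^2/4}\,Q_C(\theta(u)r)\,dr\,du .
\]
The result follows by comparing the integrands through (\ref{eq:compare}).
\end{proof}

This proves Theorem~\ref{thm:local}. By Section~\ref{sec:outline}, it also proves (\ref{eq:gw}).

\subsection{The case of equality}

A single point gives equality. Otherwise, pass to the affine hull of $\Lambda$, so that $\dim P=d\ge1$.

Suppose that equality holds in (\ref{eq:gw}). Then $\mu$ vanishes on every piece of every cell. Let $C$ be a chain of length $k<d$. The rays from $c_k$ that leave through a given facet of $F(S_k)$ form a set of directions of positive measure, on which $\theta>0$. By the second case of Theorem~\ref{thm:piece}, almost none of them are free. So the facet is $F(S_k\cup\{v\})$ for some $v$ that extends $C$.

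Descending through facets, we find that every vertex of a Voronoi cell is the point $c_d$ of a chain of length $d$. By Lemma~\ref{lem:small}, its nearest points in $\Lambda$ are exactly those of $S_d$. By the first case of Theorem~\ref{thm:piece} and Lemma~\ref{lem:small}, they form a regular simplex of edge $2$. Thus the Delaunay subdivision of $P$ is a triangulation of the required kind.

Conversely, suppose that such a triangulation exists. For a face $F$ of $P$ and $v\in\Lambda\cap F$, let $\beta(v,F)$ be the fraction of its linear span occupied by the tangent cone of $F$ at $v$. The orthogonal sums of these tangent cones with the normal cones $N_F$ partition $\R^d$ up to null sets. This gives the angle-sum relation \cite{McM}
\[
\sum_{F\ni v}\beta(v,F)\ext(F)=1 .
\]
Each $k$-face $F$ is triangulated by regular simplices of edge $2$, so $\sum_v\beta(v,F)=\alpha_k\vol_k(F)$. Summing the relation over $v\in\Lambda$ gives equality in (\ref{eq:gw}). This completes the proof of Theorem~\ref{thm:gw}.

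It remains to justify the list in the introduction when $d\ge3$. The dihedral angle $\arccos(1/d)$ of a regular simplex lies strictly between $\pi/3$ and $\pi/2$, and it differs from $2\pi/5$. Hence no $(d-2)$-face of the triangulation is interior to $P$, and by convexity each lies in at most two simplices. If a simplex had neighbors across two facets, the intersection of those facets would lie in three simplices. So the triangulation consists of one simplex or two.

\section{Sausages}\label{sec:sausage}

Let $d\ge2$, and let $\Lambda\subset\R^d$ be a packing of $n$ points with convex hull $P$. For $\rho>0$, put
\[
\gamma_k=\frac{\kappa_{d-k}\,\rho^{1-k}}{2\kappa_{d-1}},\qquad
\delta=\frac{\vol(P+\rho B)-\kappa_d\rho^d}{2\kappa_{d-1}\rho^{d-1}}-(n-1).
\]
A sausage has $\delta=0$, and $\delta>0$ means that $\Lambda$ is worse than a sausage. Since $\gamma_1=\alpha_1$, Steiner's formula and Theorem~\ref{thm:gw} give
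\begin{equation}\label{eq:delta}
\delta\ge\sum_{k=2}^d(\gamma_k-\alpha_k)V_k(P).
\end{equation}

\subsection{All dimensions}

\begin{corollary}\label{cor:param}
Let $\rho_d=(2\kappa_{d-1}\alpha_d)^{-1/(d-1)}$. For $0<\rho\le\rho_d$ and every $n$, sausages minimize $\vol(\conv\Lambda+\rho B)$ among packings of $n$ points. For $\rho<\rho_d$, they are the only minimizers.
\end{corollary}

\begin{proof}
The numbers $\alpha_k$ are the moments of a positive measure on $(0,\infty)$, so $\log\alpha_k$ is convex in $k$. The gamma function is log-convex, so $\log\gamma_k$ is concave. Thus $\log(\gamma_k/\alpha_k)$ is concave. It vanishes at $k=1$, and it is nonnegative at $k=d$ when $\rho\le\rho_d$. All coefficients in (\ref{eq:delta}) are therefore nonnegative.

If $\rho<\rho_d$, they are all positive. Then $\delta=0$ forces $P$ to be a point or a segment, of length $2(n-1)$.
\end{proof}

The first values are $\rho_2=\sqrt3/2$, $\rho_3=0.924\ldots$, and $\rho_4=0.968\ldots$.

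To recover the known sausage theorem, we check that $\rho_d>1$ for $d\ge5$. For $d=5,6,7$, this follows from the tabulated values of Rogers's bound \cite[Ch.~1]{CS}, which give $\alpha_5<0.1$, $\alpha_6<0.082$, and $\alpha_7<0.07$. For $d\ge8$, insert $|x|^2\ge(\sum x_i)^2/d$ in (\ref{eq:Qsym}) to obtain
\[
\sigma_d\le(d+1)\Bigl(2+\frac2d\Bigr)^{-d/2}\le\frac23(d+1)2^{-d/2}<\sqrt{\frac{\pi}{2(d+1)}}<\frac{\kappa_d}{2\kappa_{d-1}}.
\]
The last inequality is standard \cite[\S3]{HW}.

\subsection{Dimensions three and four}

\begin{proof}[Proof of Corollary~\ref{cor:low}]
Take $\rho=1$. Among collinear packings, the sausage is plainly the only minimizer. It suffices to show that $\delta>0$ when $\dim P\ge2$. Inequality (\ref{eq:delta}) gives
\begin{align*}
\delta&\ge0.0296\,V_2-0.027\,V_3&&(d=3),\\
\delta&\ge0.086\,V_2+0.0526\,V_3-0.01192\,V_4&&(d=4).
\end{align*}
This settles the case $\dim P<d$. Otherwise, define $r>0$ by $\vol(P)=\kappa_dr^d$. Among convex bodies of given volume, the ball minimizes each intrinsic volume \cite[Ch.~7]{Sch}. Thus $V_k(P)\ge V_k(rB)$ for all $k$, and $\vol(P+B)\ge\kappa_d(r+1)^d$.

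Let $d=3$. Then $V_2\ge2\pi r^2$, so
\[
\delta\ge\pi r^2(0.0592-0.036\,r).
\]
This is positive for $r\le1.6$. For $r>1.6$ and $n\le12$, the definition of $\delta$ gives
\[
\delta>\tfrac23(2.6^3-1)-11>0 .
\]

Let $d=4$. Then $V_2\ge3\pi r^2$ and $V_3\ge\pi^2r^3$, so
\[
\delta\ge\pi r^2\,(0.258+0.0526\,\pi r-0.00596\,\pi r^2).
\]
The last factor is concave and is positive at $r=0$ and at $r=10.15$. Hence $\delta>0$ for $r\le10.15$. For $r>10.15$ and $n\le9100$,
\[
\delta>\tfrac{3\pi}{16}(11.15^4-1)-9099>0.\qedhere
\]
\end{proof}

The exact number of balls at which the sausage ceases to be optimal remains open in both dimensions.

\begin{thebibliography}{99}

\bibitem{BG} U. Betke and P. Gritzmann. \"Uber L. Fejes T\'oths Wurstvermutung in kleinen Dimensionen. \emph{Acta Math. Hungar.} 43, 1984.

\bibitem{BH} U. Betke and M. Henk. Finite packings of spheres. \emph{Discrete Comput. Geom.} 19, 1998.

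\bibitem{BHW} U. Betke, M. Henk, and J. M. Wills. Finite and infinite packings. \emph{J. Reine Angew. Math.} 453, 1994.

\bibitem{Bor} K. B\"or\"oczky, Jr. About four-ball packings. \emph{Mathematika} 40, 1993.

\bibitem{Chun} J. H. Chun. On the sausage catastrophe in 4 dimensions. arXiv:2302.11555.

\bibitem{CS} J. H. Conway and N. J. A. Sloane. \emph{Sphere Packings, Lattices and Groups}. Springer, third edition, 1999.

\bibitem{GW86} P. Gritzmann and J. M. Wills. An upper estimate for the lattice point enumerator. \emph{Mathematika} 33, 1986.

\bibitem{GW93} P. Gritzmann and J. M. Wills. Finite packing and covering. In \emph{Handbook of Convex Geometry}. North-Holland, 1993.

\bibitem{Gro} H. Groemer. \"Uber die Einlagerung von Kreisen in einen konvexen Bereich. \emph{Math. Z.} 73, 1960.

\bibitem{Had} H. Hadwiger. Das Wills'sche Funktional. \emph{Monatsh. Math.} 79, 1975.

\bibitem{HM} T. C. Hales and S. McLaughlin. The dodecahedral conjecture. \emph{J. Amer. Math. Soc.} 23, 2010. arXiv:math/9811079.

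\bibitem{HW} M. Henk and J. M. Wills. Packings, sausages and catastrophes. arXiv:2005.04267.

\bibitem{Mar} C. Marchal. Study of the Kepler's conjecture: the problem of the closest packing. \emph{Math. Z.} 267, 2011.

\bibitem{McM} P. McMullen. Non-linear angle-sum relations for polyhedral cones and polytopes. \emph{Math. Proc. Cambridge Philos. Soc.} 78, 1975.

\bibitem{Oler} N. Oler. An inequality in the geometry of numbers. \emph{Acta Math.} 105, 1961.

\bibitem{Ran} R. A. Rankin. The closest packing of spherical caps in $n$ dimensions. \emph{Proc. Glasgow Math. Assoc.} 2, 1955.

\bibitem{Rog58} C. A. Rogers. The packing of equal spheres. \emph{Proc. London Math. Soc.} (3) 8, 1958.

\bibitem{Rog64} C. A. Rogers. \emph{Packing and Covering}. Cambridge University Press, 1964.

\bibitem{Sch} R. Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}. Cambridge University Press, second edition, 2014.

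\bibitem{Sau} The sausage conjecture in dimensions five and higher. Preprint, arXiv:2612.12173, 2026.

\bibitem{MW} Sausage conjecture. \emph{MathWorld}, \texttt{mathworld.wolfram.com/SausageConjecture.html}.

\end{thebibliography}

\end{document}
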